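\documentclass[12pt, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Harmonic manifolds of rank one]{A short proof of the characterization
of harmonic manifolds of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
G.~Knieper proved that four properties of a simply connected noncompact harmonic
manifold are equivalent: Gromov hyperbolicity, purely exponential volume growth,
rank one, and the Anosov property of the geodesic flow. In the first part of this
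paper we give a short proof which starts from the Jacobi equation and quotes no
criterion for either kind of hyperbolicity.

Knieper also showed that these properties hold if the manifold is nonflat and has
no focal points. In the second part, which is not needed for the first, we prove
this by a different argument that makes no assumption on focal points.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A complete Riemannian manifold is harmonic if its volume density in geodesic polar
coordinates is a function $f$ of the radius alone. The conjecture of
A.~Lichnerowicz \cite{Li} predicts that such a manifold is flat or locally
symmetric of rank one. It is true when the universal cover is compact, by
Z.~Szab\'o \cite{Sz}, while E.~Damek and F.~Ricci \cite{DR} found noncompact
counterexamples. On a simply connected noncompact harmonic manifold $X$, the
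quotient $f'/f$ tends to a constant $h\ge0$, the mean curvature of the horospheres.
If $h=0$ then $X$ is flat, by work of Y.~Nikolayevsky \cite{Ni} and of A.~Ranjan
and H.~Shah \cite{RSh}.

The main theorem of G.~Knieper's paper \cite{Kn} says that Gromov hyperbolicity,
purely exponential volume growth, rank one and the Anosov property of the geodesic
flow are equivalent for $X$. His proof passes between rank one and the Anosov
property by a theorem of J.~Bolton \cite{Bo}. It obtains Gromov hyperbolicity from
the divergence criterion \cite[III.H.1.26]{BH}, and it bounds the volume by a chain
of lemmas which place a spherical cone inside a horospherical one. A.~Zimmer
\cite{Zi} treated compact asymptotically harmonic manifolds, using theorems of
P.~Eberlein \cite{Eb} and M.~Coornaert \cite{Co}. Knieper and N.~Peyerimhoff
\cite{KP2} extended the scheme of \cite{Kn} to asymptotically harmonic manifolds
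with bounded $R$ and $\nabla R$.

Our aim is a direct proof of this equivalence, stated below as
Theorem~\ref{main}. The only facts about harmonic manifolds that it takes for
granted are that $X$ has constant Ricci curvature and no conjugate points. It uses
none of the criteria just mentioned, no comparison theorem, no Busemann functions,
and not the flatness theorem for $h=0$.

Section 2 relates volume growth to rank. This material is known, and we include the
proofs for completeness. The limit tensors go back to L.~Green \cite{Gr}, the
determinant formula and its consequence are from \cite{Ni} and \cite{Kn}, and the
trace formulas appear in \cite{KP1}.

In Section 3 a one-line identity of Picone type replaces Bolton's theorem. It gives
both the Anosov estimates and the exponential growth of Jacobi fields vanishing at
a point. Detecting hyperbolicity by a monotone quadratic form is a familiar idea,
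see J.~Lewowicz \cite{Le} and M.~Wojtkowski \cite{Wo}. The step from the Anosov
property back to rank one follows \cite{Eb}.

In Section 4 both implications involving Gromov hyperbolicity are read off from a
point $p$ on one side of a triangle. In rank one, a distant segment subtends a
small angle at $p$, so the other two sides cannot both be distant. This is the
visibility property of Eberlein and B.~O'Neill \cite{EO}, whose link with thin
triangles is well known in nonpositive curvature \cite[III.H.1]{BH}. Conversely, if
triangles are thin, then two shadows of one ball about $p$ cover all of $X$, and
this bounds the volume. Estimating growth by shadows is in the spirit of \cite{Co}
and \cite{Kn}; using two opposite shadows makes the cone lemmas unnecessary. The
proof of Theorem~\ref{main} is complete at the end of this section.

Section 5 and the appendix concern the second result of \cite{Kn}, that a nonflat
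$X$ without focal points has rank one. We show that $h>0$ is enough. This answers
Question (A) of \cite{KP1}, which to our knowledge was open. With the known
rigidity theorems it gives the Lichnerowicz conjecture for all compact harmonic
manifolds.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Volume growth and rank}

Throughout, $X$ is a complete, simply connected, noncompact harmonic manifold of
dimension $n\ge2$. It has constant Ricci curvature $\Ric$ and no conjugate points
\cite[Chapter 6]{Be}. Hence every $\exp_p$ is a diffeomorphism and all geodesics
minimize.

For a unit vector $v\in SX$ let $c_v$ be the geodesic with $\dot c_v(0)=v$, and let
$\phi^tv=\dot c_v(t)$. We identify the normal spaces of $c_v$ with $v^\perp$ by
parallel transport and write $R(t)=R(\cdot,\dot c_v(t))\dot c_v(t)$. A Jacobi
tensor is a matrix solution of $Y''+RY=0$. The Wronskian $(Y')^*Z-Y^*Z'$ of two
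Jacobi tensors is constant. If it vanishes for $Z=Y$, then wherever $Y$ is
invertible, $V=Y'Y^{-1}$ is a symmetric solution of the Riccati equation
\begin{equation}\label{riccati}
V'+V^2+R=0 .
\end{equation}

Let $A_v$ and $B_v$ be the Jacobi tensors with $A_v(0)=B_v'(0)=0$ and
$A_v'(0)=B_v(0)=\id$. Harmonicity means that $f(t)=\det A_v(t)$ is independent of
$v$. Put $H=f'/f$ and, for $r>0$,
$$
S_r(v)=-A_v(r)^{-1}B_v(r),\qquad U_r(v)=-S_r(-v).
$$
The Jacobi tensors $B_v+A_vS_r(v)$ and $B_v+A_vU_r(v)$ equal $\id$ at $0$ and
vanish at $r$ and $-r$ respectively. Therefore, with $w=\phi^{-r}v$,
\begin{equation}\label{shift}
B_v(t)+A_v(t)U_r(v)=A_w(r+t)A_w(r)^{-1}.
\end{equation}
Differentiating at $t=0$ gives $U_r(\phi^rw)=A_w'(r)A_w(r)^{-1}$. So $U_r$ and
$S_r$ are symmetric, and $\tr U_r=-\tr S_r=H(r)$.

\begin{lemma}\label{basic}
Let $r,t>0$ and $G_t(v)=(A_v^*A_v)^{-1}(t)$.
\begin{enumerate}
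\item[(a)] $\partial_tS_t=G_t$. In particular
$\|A_v(t)^{-1}\|^2\le\tr G_t=-H'(t)$.
\item[(b)] $U_r-S_t$ is positive definite, with determinant
$\dfrac{f(r+t)}{f(r)f(t)}$.
\item[(c)] As $r\to\infty$, $H(r)$ decreases to a limit $h\ge0$, and $U_r,S_r$
converge uniformly on $SX$ to limits $U\ge S$ with $\tr U=-\tr S=h$.
\item[(d)] $U(\phi^sv)$ and $S(\phi^sv)$, $s\in\R$, solve \eqref{riccati}, and
$\tr U^2=\tr S^2=-\Ric$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $A'A^{-1}$ is symmetric and $(A')^*B-A^*B'=\id$,
$$
(-A^{-1}B)'=A^{-1}(A^*)^{-1}\big((A')^*B-A^*B'\big)=(A^*A)^{-1}.
$$

(b) The left side of \eqref{shift} is $A_v(t)(U_r-S_t)$, which gives the
determinant. It never vanishes, and $-tS_t\to\id$ as $t\to0$. Hence $U_r-S_t>0$.

(c) By (a), $S_r$ increases and $U_r$ decreases, so by (b) they have limits
$S\le U$. Taking traces gives the claims on $H$ and $h$. The convergence is uniform
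because $U_r-U$ and $S-S_r$ are nonnegative with trace $H(r)-h$.

(d) $U(\phi^sv)$ is the locally uniform limit of the solutions $U_{r+s}(\phi^sv)$
of \eqref{riccati}, and $S(v)=-U(-v)$. Now take the trace of \eqref{riccati}.
\end{proof}

By (c), the function $f$ is increasing and
\begin{equation}\label{ratio}
\lim_{r\to\infty}\frac{f(r+t)}{f(r)}=e^{ht}.
\end{equation}

\begin{dfn}
Put $D=U-S$. The rank of $X$ is the minimum of $1+\dim\ker D(v)$ over $v\in SX$.
The volume growth is purely exponential if $h>0$ and $f(t)e^{-ht}$ lies between two
positive constants for $t\ge1$.
\end{dfn}

\begin{cor}\label{growth}
The following are equivalent: $f(t)e^{-ht}$ is bounded above; $X$ has rank one; the
volume growth is purely exponential. In this case there is $\rho>0$ with
$\rho\id\le D\le2h\id$ on $SX$.
\end{cor}

\begin{proof}
Lemma \ref{basic}(b) and \eqref{ratio} give $\det(U-S_t)=e^{ht}/f(t)$. This
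decreases to $\det D(v)$, which is thus independent of $v$, and is positive exactly
when $f(t)e^{-ht}$ is bounded. In that case $2h=\tr D>0$, the increasing function
$f(t)e^{-ht}$ has a positive lower bound on $[1,\infty)$, and we may take
$\rho=(2h)^{2-n}\det D$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The geodesic flow in rank one}

\begin{lemma}\label{picone}
Let $V,W$ be symmetric solutions of \eqref{riccati} on $[s,t]$ such that
$\rho\id\le V-W\le K\id$, where $\rho>0$. If $J'=VJ$, then
$$
|J(t)|^2\ge\frac{\rho}{K}\,e^{\rho(t-s)}|J(s)|^2 .
$$
\end{lemma}

\begin{proof}
The function $Q=\langle(V-W)J,J\rangle$ satisfies
$$
Q'=\big\langle\big(W^2-V^2+V(V-W)+(V-W)V\big)J,J\big\rangle=|(V-W)J|^2 .
$$
So $Q'\ge\rho Q$, while $\rho|J|^2\le Q\le K|J|^2$.
\end{proof}

A vector $\xi\in T_vSX$ is the pair of initial values $(J(0),J'(0))$ of a Jacobi
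field along $c_v$ with $J'(0)\perp v$. We have $d\phi^t\xi=(J(t),J'(t))$, and the
Sasaki norm is given by $\|(x,y)\|^2=|x|^2+|y|^2$.

\begin{dfn}
The geodesic flow is Anosov if there are constants $a,b>0$ and an invariant
splitting $T_vSX=E^s(v)\oplus E^u(v)\oplus\R(v,0)$ such that $d\phi^t|_{E^s}$ and
$d\phi^{-t}|_{E^u}$ have norm at most $ae^{-bt}$ for all $t\ge0$.
\end{dfn}

\begin{prop}\label{anosov}
$X$ has rank one if and only if its geodesic flow is Anosov.
\end{prop}

\begin{proof}
Let $\Gamma_U(v)=\{(x,U(v)x)\mid x\in v^\perp\}$, and define $\Gamma_S(v)$ in the
same way. By Lemma \ref{basic}(c),(d) these are continuous invariant subbundles of
dimension $n-1$, on which $\|(x,y)\|$ is uniformly comparable to $|x|$. They
intersect trivially exactly where $D$ is invertible.

If the rank is one, Lemma \ref{picone} with $V=U$, $W=S$ and $K=2h$ gives the
required estimate on $E^u=\Gamma_U$. Reversing the geodesic gives it on
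$E^s=\Gamma_S$.

Conversely, let the flow be Anosov and let $J$ be the Jacobi field of
$(x,y)\in E^s(v)$. Its tangential part is constant and $J(t)\to0$, so $x\perp v$.
From $J=B_vx+A_vy$ we get
$$
y-S_t(v)x=A_v(t)^{-1}J(t).
$$
By Lemma \ref{basic}(a), $\int_1^\infty\|A_v(t)^{-1}\|^2dt\le H(1)-h$, so the right
side tends to zero along a sequence $t\to\infty$. Thus $E^s\subset\Gamma_S$, and
likewise $E^u\subset\Gamma_U$. Since $E^s\oplus E^u$ has dimension $2n-2$, it
follows that $\Gamma_S\cap\Gamma_U=0$.
\end{proof}

\begin{cor}\label{expand}
If $X$ has rank one, there is $C>0$ such that
$\|A_v(t)^{-1}\|\le Ce^{-\rho t/2}$ for all $v\in SX$ and $t\ge1$.
\end{cor}

\begin{proof}
Use Lemma \ref{picone} on $[1,t]$ with $J=A_vx$, $V(t)=U_t(\phi^tv)$ and
$W(t)=S(\phi^tv)$. Here $V-W\ge D\ge\rho\id$ and $\tr(V-W)\le2H(1)$. Finally
$|x|^2\le-H'(1)\,|J(1)|^2$ by Lemma \ref{basic}(a).
\end{proof}

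%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gromov hyperbolicity}

\begin{dfn}
$X$ is Gromov hyperbolic if there is $\delta>0$ such that, in every geodesic
triangle, any point of one side is within distance $\delta$ of one of the other
sides.
\end{dfn}

Let $\gamma$ be a unit speed curve from $x$ to $y$ which avoids $p$. Write
$\gamma(s)=c_{v(s)}(r(s))$ with $v(s)\in S_pX$ and $r(s)>0$. The component of
$\dot\gamma$ orthogonal to the radial direction is $A_v(r)v'$, so the angle at $p$
satisfies
\begin{equation}\label{angle}
\angle_p(x,y)\le\int|v'(s)|\,ds\le\int\big\|A_{v(s)}(r(s))^{-1}\big\|\,ds .
\end{equation}

\begin{prop}\label{thin}
If $X$ has rank one, then it is Gromov hyperbolic.
\end{prop}

\begin{proof}
Let $\gamma$ be a geodesic segment at distance $\ell\ge1$ from $p$, parametrized so
that $r(0)=\ell$. Then $r(s)\ge\ell$ and $|s|\le r(s)+\ell\le2r(s)$, hence
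$r(s)\ge\ell/2+|s|/4$. By \eqref{angle} and Corollary \ref{expand}, the angle which
$\gamma$ subtends at $p$ is at most
$$
C\int_{\R}e^{-\rho\ell/4-\rho|s|/8}\,ds=\frac{16C}{\rho}\,e^{-\rho\ell/4}.
$$
Choose $\delta\ge1$ so that this is less than $\pi/2$ for $\ell\ge\delta$. If a
point $p\in[x,y]$ had distance greater than $\delta$ from both $[x,z]$ and $[z,y]$,
we would get
\[
\pi=\angle_p(x,y)\le\angle_p(x,z)+\angle_p(z,y)<\pi .\qedhere
\]
\end{proof}

\begin{prop}\label{shadow}
If $X$ is Gromov hyperbolic, then its volume growth is purely exponential.
\end{prop}

\begin{proof}
Fix $v\in S_pX$, $r>0$ and $s>2\delta$. Put $o_\pm=c_v(\pm s)$ and
$$
\Omega_\pm=\{u\in S_{o_\pm}X\mid d(c_u(s),p)\le2\delta\}.
$$
The points $c_u(t)$ with $u\in\Omega_\pm$ and $s\le t\le s+1$ lie in the closed
ball of radius $2\delta+1$ about $p$. If $m$ is the volume of this ball and
$|\cdot|$ denotes spherical measure, then $|\Omega_\pm|\,f(s)\le m$, because $f$
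increases.

Let $r\le d(p,z)\le r+1$. Since $p\in[o_-,o_+]$, for one of the two signs the side
$[o_\pm,z]$ contains a point $c_u(\tau)$ within $\delta$ of $p$, where $u$ is the
initial vector of that side. Then $|\tau-s|\le\delta$, and so
$$
u\in\Omega_\pm,\qquad s+r-2\delta\le d(o_\pm,z)\le s+r+1 .
$$
We estimate the volume of the set of all such $z$ from below in polar coordinates
about $p$, and from above in polar coordinates about $o_+$ and $o_-$:
\begin{align*}
|S_pX|\,f(r)&\le\big(|\Omega_+|+|\Omega_-|\big)(2\delta+1)f(s+r+1)\\
&\le2m(2\delta+1)\frac{f(s+r+1)}{f(s)} .
\end{align*}
Let $s\to\infty$. By \eqref{ratio}, $f(r)e^{-hr}$ is bounded, and Corollary
\ref{growth} applies.
\end{proof}

We have arrived at the main theorem of \cite{Kn}.

\begin{theorem}\label{main}
For a complete, simply connected, noncompact harmonic manifold $X$ of dimension at
least two, each of these conditions implies the others:
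\begin{enumerate}
\item[(i)] $X$ is Gromov hyperbolic;
\item[(ii)] the volume growth of $X$ is purely exponential;
\item[(iii)] $\rank X=1$;
\item[(iv)] the geodesic flow of $X$ is Anosov for the Sasaki metric.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{shadow}, Corollary \ref{growth} and Proposition \ref{thin} give
(i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(i). Proposition \ref{anosov} is
(iii)$\Leftrightarrow$(iv).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonflat harmonic manifolds}

We now show that the four conditions hold whenever $h>0$. If they failed, the
normalized tensors $S-S_T$ would have a limit $P$ with two incompatible properties.
Busemann functions would vary in a controlled way along the image of $P$, and they
would also satisfy a Hardy inequality for $P$.

Fix $p\in X$. The symbols $\nabla$, $\dv$ and $\int_\Sigma$ refer to the round
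sphere $\Sigma=S_pX$. We extend endomorphisms of $v^\perp=T_v\Sigma$ to $T_pX$ by
zero on $v$. Put
$$
\lambda=-H',\qquad\eta=H-h,\qquad
P_T=\frac{S-S_T}{\eta(T)}=\frac1{\eta(T)}\int_T^\infty G_t\,dt .
$$
Then $\eta(T)=\int_T^\infty\lambda>0$, $P_T\ge0$ and $\tr P_T=1$. The trace of
\eqref{riccati} gives $\lambda(t)=\tr U_t^2+\Ric$, so $\lambda(t)\to0$ as
$t\to\infty$ by Lemma \ref{basic}(d). Since the density does not depend on $v$, the
Laplacian of $X$ in polar coordinates about $p$ is
\begin{equation}\label{laplace}
\Delta u=\partial_t^2u+H(t)\,\partial_tu+\dv(G_t\nabla u).
\end{equation}
The same formula about any point $q$ gives $\Delta d(q,\cdot)=H(d(q,\cdot))$.

Let $q\in X$ and $r=d(p,q)$. For $t>r$ and $v\in\Sigma$ put
$$
\beta_t(v)=d(q,c_v(t))-t,\qquad\alpha_t(v)=\angle_{c_v(t)}(p,q).
$$
Splitting the unit gradient of $d(q,\cdot)$ into its radial and spherical parts
gives
\begin{equation}\label{eikonal}
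\partial_t\beta_t=\cos\alpha_t-1,\qquad
\langle G_t\nabla\beta_t,\nabla\beta_t\rangle=\sin^2\alpha_t .
\end{equation}

\begin{lemma}\label{smallangle}
For all sufficiently large $T$ and all $v\in\Sigma$,
$$
\int_T^\infty\alpha_t(v)^2\,dt\le2r^2\eta(T-r).
$$
In particular, $\beta_t$ converges uniformly to a continuous function $b_q$ on
$\Sigma$.
\end{lemma}

\begin{proof}
Let $\gamma:[0,r]\to X$ be the geodesic from $p$ to $q$, and let
$d_s(t)=d(\gamma(s),c_v(t))\ge t-r$. By \eqref{angle} and Lemma \ref{basic}(a),
every subsegment of $\gamma$ subtends at $c_v(t)$ an angle of at most
$\int_0^r\lambda(d_s(t))^{1/2}ds$. Since $\lambda\to0$, this is less than $\pi/3$
for large $t$, uniformly in $v$, and then $d_s'(t)\ge1/2$. The Cauchy--Schwarz
inequality and a change of variable give
$$
\int_T^\infty\alpha_t^2\,dt\le r\int_0^r\!\int_T^\infty\lambda(d_s(t))\,dt\,ds
\le2r^2\eta(T-r).
$$
The last claim follows from $|\partial_t\beta_t|\le\alpha_t^2/2$.
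\end{proof}

Assume now that $h>0$ and that the growth is not purely exponential. Since $\eta$
is the logarithmic derivative of $f(t)e^{-ht}$, we have
$\int_1^\infty\eta=\infty$. For every integer $i\ge1$ there is then $T_i\ge2i$ with
\begin{equation}\label{slow}
\eta(T_i-i)\le(1+1/i)\,\eta(T_i+i),
\end{equation}
for otherwise the decreasing function $\eta$ would decay exponentially. By Lemma
\ref{compact} of the appendix, along a subsequence $P_{T_i}$ converges uniformly on
a nonempty open set $O\subset\Sigma$ to a \emph{smooth} field $P$, with $P\ge0$ and
$\tr P=1$. All limits in $i$ below are taken along this subsequence.

\begin{lemma}\label{lipschitz}
Let $e\in T_pX$ be a unit vector and let $Y$ be the vector field $Y(v)=P(v)e$ on
$O$. For every $q\in X$ and every integral curve $\sigma$ of $Y$, the function
$b_q\circ\sigma$ is Lipschitz with constant $2r$, where $r=d(p,q)$.
\end{lemma}

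\begin{proof}
Put $\ell(v)=\langle v,e\rangle$. The derivative of $x\mapsto d(x,c_v(t))$ at $p$
in the direction $e$ is $-\ell(v)$. Differentiating
$\Delta d(x,\cdot)=H(d(x,\cdot))$ in $x$ and using \eqref{laplace}, we obtain the
known identity $\dv(G_te)=\dv(G_t\nabla\ell)=-\lambda(t)\ell$. Averaging in $t$ and
passing to the limit in the sense of distributions gives $\dv Y=-\ell$.

For $\psi\in C_c^\infty(O)$, integration by parts and \eqref{eikonal} yield
\begin{align*}
\Big|\int_\Sigma\beta_t\big(\langle G_te,\nabla\psi\rangle
-\lambda(t)\ell\psi\big)\Big|
&=\Big|\int_\Sigma\psi\,\langle G_te,\nabla\beta_t\rangle\Big|\\
&\le\int_\Sigma|\psi|\,\lambda(t)^{1/2}\alpha_t .
\end{align*}
Integrate over $t\ge T_i$ and divide by $\eta(T_i)$. On the left, replacing
$\beta_t$ by $b_q$ causes an error tending to zero, since $\beta_t\to b_q$
uniformly and $\|G_t\|\le\lambda(t)$. On the right, use the Cauchy--Schwarz
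inequality, Lemma \ref{smallangle} and \eqref{slow}. In the limit,
$$
\Big|\int_\Sigma b_q\dv(\psi Y)\Big|\le\sqrt2\,r\int_\Sigma|\psi| .
$$
So the distributional derivative $Yb_q$ is bounded by $2r$. As $b_q$ is continuous,
the claim follows by mollifying in coordinates which straighten $Y$. Integral
curves through zeros of $Y$ are constant.
\end{proof}

\begin{lemma}\label{hardy}
Let $q\in X$, $M>0$ and $\chi\in C_c^\infty(O)$. If $b_q<-M$ on the support of
$\chi$, then
$$
M\int_\Sigma\chi^2\le\frac2h\int_\Sigma\langle P\nabla\chi,\nabla\chi\rangle .
$$
\end{lemma}

\begin{proof}
Normalize $\int_\Sigma\chi^2=1$ and put
$I(t)=\int_\Sigma\chi^2(1-\cos\alpha_t)\ge0$. Applied to $d(q,\cdot)=t+\beta_t$,
formula \eqref{laplace} reads
$$
\partial_t\cos\alpha_t+H(t)\cos\alpha_t+\dv(G_t\nabla\beta_t)=H(t+\beta_t).
$$
Multiplying by $\chi^2$ and integrating by parts, we get
\begin{align*}
-I'(t)={}&\int_\Sigma\chi^2\big(H(t+\beta_t)-H(t)\big)\\
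&+\int_\Sigma\Big(\chi^2H(t)(1-\cos\alpha_t)
+2\chi\langle G_t\nabla\beta_t,\nabla\chi\rangle\Big).
\end{align*}
For large $t$ we have $\beta_t\le-M$ on the support of $\chi$, so the first
integral is at least $\eta(t-M)-\eta(t)$. In the second,
$H(t)(1-\cos\alpha_t)\ge\frac h2\langle G_t\nabla\beta_t,\nabla\beta_t\rangle$ by
\eqref{eikonal}. Completing the square gives
$$
-I'(t)\ge\eta(t-M)-\eta(t)
-\frac2h\int_\Sigma\langle G_t\nabla\chi,\nabla\chi\rangle .
$$
For large $i$, Lemma \ref{smallangle} shows
$\int_{T_i}^\infty I\le r^2\eta(T_i-r)$. So some $T\in[T_i,T_i+i]$ has
$I(T)\le r^2\eta(T_i-r)/i$. Integrate the last display over $[T,\infty)$. Since
$I\ge0$, $G_t\ge0$ and
$$
\int_T^\infty\big(\eta(t-M)-\eta(t)\big)\,dt=\int_{T-M}^T\eta\ \ge\ M\eta(T_i+i),
$$
we find
$$
M\eta(T_i+i)\le\frac{r^2}{i}\,\eta(T_i-r)
+\frac2h\,\eta(T_i)\int_\Sigma\langle P_{T_i}\nabla\chi,\nabla\chi\rangle .
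$$
Divide by $\eta(T_i)$ and let $i\to\infty$, using \eqref{slow}.
\end{proof}

We use the Chow--Rashevskii theorem in its local form \cite[Chapter 2]{Mo}. If
smooth vector fields $Y_j$ and their iterated brackets span every tangent space of
a manifold, then for each $\varepsilon>0$ the points reached from a given point by
following the fields $\pm Y_j$ for total time at most $\varepsilon$ form a
neighborhood of that point.

\begin{theorem}\label{positive}
If $h>0$, then $X$ satisfies the four conditions of Theorem \ref{main}.
\end{theorem}

\begin{proof}
Otherwise we have $O$ and $P$ as above. Let $Y_j=Pe_j$ for an orthonormal basis
$e_1,\dots,e_n$ of $T_pX$. Choose $v_0\in O$ where the span of the $Y_j$ and their
iterated brackets has maximal dimension $k$. Then $k\ge1$, and near $v_0$ these
spans form an involutive distribution of dimension $k$. The Frobenius theorem gives
a box of coordinates $(x,y)\in\R^k\times\R^{n-1-k}$ in $O$, centered at $v_0$, in
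which the leaves are the sets $y=\mathrm{const}$. We take it so small that the
volume density of $\Sigma$ lies between positive constants.

By the Chow--Rashevskii theorem on the leaf $y=0$, there is a closed ball
$K\subset\R^k$ about $0$ such that every point of $K\times\{0\}$ is reached from
$v_0$ along the $\pm Y_j$ in time at most $1/4$. Fix a nonzero smooth function
$\chi_1(x)$ supported in $K$.

Now let $r>0$ and $q=c_{v_0}(r)$. Then $b_q(v_0)=-r$, so $b_q\le-r/2$ on
$K\times\{0\}$ by Lemma \ref{lipschitz}. By continuity there is a nonzero smooth
$\chi_2(y)$, supported near $0$, such that $b_q<-r/3$ on the support of
$\chi=\chi_1\chi_2$. (If $k=n-1$, take $\chi_2=1$.) The image of the symmetric
tensor $P$ is tangent to the leaves, so $P\nabla\chi_2=0$. By Fubini's theorem,
$$
\int_\Sigma\langle P\nabla\chi,\nabla\chi\rangle
=\int_\Sigma\chi_2^2\,\langle P\nabla\chi_1,\nabla\chi_1\rangle
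\le C_1\int_\Sigma\chi^2 ,
$$
where $C_1$ does not depend on $\chi_2$, and hence not on $r$. Lemma \ref{hardy}
gives $r/3\le2C_1/h$ for all $r>0$, which is absurd.
\end{proof}

\begin{cor}
Every nonflat, simply connected, noncompact harmonic manifold satisfies the four
conditions of Theorem \ref{main}. Every compact harmonic manifold is flat or
locally symmetric of rank one.
\end{cor}

\begin{proof}
The first claim follows because $h=0$ forces flatness \cite{Ni,RSh}. For a compact
harmonic manifold with compact universal cover, the second claim is Szab\'o's
theorem \cite{Sz}. If the cover is noncompact and nonflat, the geodesic flow is
Anosov by the first claim. We conclude as in \cite{Kn}: by \cite{FL}, \cite{BFL}
and \cite{BCG}, a compact manifold with Anosov geodesic flow whose horospheres all
have the same constant mean curvature is locally symmetric of negative curvature.
\end{proof}

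%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}

The following lemma was used only in Section 5. Its proof needs two standard
results. An Einstein metric is real analytic \cite{DK}. By the Tarski--Seidenberg
theorem \cite{BCR}, a coordinate projection of a set defined by a finite Boolean
combination of polynomial sign conditions is again such a set.

\begin{lemma}\label{compact}
For every sequence $T_i>0$, some subsequence of $P_{T_i}$ converges uniformly on a
nonempty open subset of $\Sigma$ to a smooth limit.
\end{lemma}

\begin{proof}
\emph{Step 1: $S_t$ is recognized by a determinant.} Let $\mathcal Z$ be the real
algebraic set of pairs $(v,Z)$, where $v\in\Sigma$ and $Z$ is a symmetric
endomorphism of $T_pX$ with $Zv=0$. For such a pair let $Y=B_v+A_vZ$ on $v^\perp$.
We claim that, for $t>0$,
\begin{equation}\label{recognize}
Z=S_t(v)\iff\det Y(s)=\frac{f(t-s)}{f(t)}\quad\text{for all }s .
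\end{equation}
If $Z=S_t(v)$, then $Y(s)=A_w(t-s)A_w(t)^{-1}$ with $w=-\phi^tv$, which gives the
formula. Conversely, the formula makes $\det Y$ vanish to order $n-1$ at $t$. As
$Z$ is symmetric, $Y^*Y'=(Y')^*Y$. So $Y'(t)$ maps $\ker Y(t)$ into the orthogonal
complement of the image of $Y(t)$, and it does so injectively by uniqueness for the
Jacobi equation. In a basis adapted to $\ker Y(t)$ one sees that $\det Y$ vanishes
at $t$ to order exactly $\dim\ker Y(t)$. Hence $Y(t)=0$, that is, $Z=S_t(v)$.

\emph{Step 2: the graphs of the $S_t$ are fibers of one polynomial map.} The $j$th
derivative of $R(s)$ at $0$ is the $j$th covariant derivative of the curvature
tensor at $p$, evaluated on copies of $v$, so it is polynomial in $v$. Extend $Y$
by the identity on $v$. The Jacobi equation then shows that the Taylor coefficients
of $\det Y$ at $0$ are polynomials $\theta_j(v,Z)$. They determine $\det Y$, by
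analyticity. By Hilbert's basis theorem, the ideal generated by all differences
$\theta_j(v,Z)-\theta_j(\tilde v,\tilde Z)$ is generated by those with $j\le N$,
for some $N$. With \eqref{recognize}, this shows that for every $t>0$ the graph of
$S_t$ over $\Sigma$ is a fiber of
$\theta=(\theta_0,\dots,\theta_N):\mathcal Z\to\R^{N+1}$.

\emph{Step 3: equations of bounded degree.} Use stereographic coordinates
$x\in\R^{n-1}$ on $\Sigma$, and a fixed orthonormal basis of $T_pX$. Let $u(x)$ be
a matrix entry of $a(S_{t'}-S_t)$, where $a\in\R$ and $t,t'>0$. By Step 2 and the
Tarski--Seidenberg theorem, the graph of $u$ is described by sign conditions on a
fixed finite list of polynomials in $(x,u)$ and in parameters, namely $a$ and two
values of $\theta$. Insert the parameters, and let $Q$ be the product of those
polynomials which do not become identically zero. The graph has empty interior, so
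$Q$ vanishes on it. Thus
$$
Q(x,u(x))=0,\qquad Q\ne0,\qquad\deg Q\le d,
$$
with $d$ independent of $a,t,t'$. This property passes to pointwise limits of
functions $u$: normalize the coefficient vectors to length one and take a
convergent subsequence. Letting $t'\to\infty$, we see that the entries of every
$P_T$ have it.

\emph{Step 4: convergence.} Let $u_i$ be a fixed entry of $P_{T_i}$. It is
continuous, and $|u_i|\le1$. Along a subsequence the normalized polynomials $Q_i$
converge to some $Q\ne0$. Every nonempty open set contains a closed ball on which
$Q(x,\cdot)$ is never the zero polynomial and its distinct real roots are smooth
functions $w_1<\dots<w_l$. Indeed, it suffices to avoid the zeros of the leading
coefficient of $Q$ in $u$ and of the discriminant of its squarefree part. By
compactness, the distance from $u_i(x)$ to $\{w_1(x),\dots,w_l(x)\}$ tends to zero
uniformly on this ball. The ball is connected, so a subsequence of $u_i$ converges
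uniformly to a single $w_j$. Repeat this for the other entries, shrinking the ball
each time.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
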